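\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{clm}{Claim}
\newtheorem{cor}{Corollary}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Simplicity vs. smoothness]{SIMPLICITY VERSUS SMOOTHNESS FOR GROUPS OF DIFFEOMORPHISMS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a modulus of continuity $\omega$, consider the compactly supported
diffeomorphisms of an $n$-manifold that are isotopic to the identity and whose
$k$-th derivative has modulus $\omega$. Mather proved that this group is
simple, but for $k=n$ and $k=n+1$ his proof needs a condition on $\omega$. We
remove this condition whenever $(n,k)\ne(1,1)$. For $n=k=1$ we prove
simplicity for every $\omega$ bounded by a positive power. The main tool is a
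probabilistic construction of expanding families of diffeomorphisms that
withstands perturbations made by an adversary. These results extend theorems
of Mather and Chang--Kim--Koberda.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M$ be a connected smooth $n$-manifold without boundary. For
$1\le k\le\infty$, write $\Diff^k_0(M)$ for the group of $C^k$ diffeomorphisms
of $M$ joined to the identity by a compactly supported isotopy. Epstein [E]
showed that its commutator subgroup is simple. Hence the group is simple
exactly when it is \emph{perfect}, that is, generated by commutators. The
following theorem is due to Thurston [T] for $k=\infty$ and to Mather [M1, M2]
for finite $k$.

\begin{thm}\label{T:Mather}
If $k\neq n+1$, then $\Diff^k_0(M)$ is simple.
\end{thm}

Mather's proof goes through finer classes of smoothness. By a \emph{modulus of
continuity} we mean a continuous, non-decreasing, concave function
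$\omega:[0,1]\to[0,\infty)$ vanishing only at $0$. For finite $k$, let
$\Diff^{k,\omega}_0(M)$ be the subgroup of those $f\in\Diff^k_0(M)$ that
satisfy, locally in charts,
\[
|D^kf(x)-D^kf(y)|\le C(f)\,\omega(|x-y|).
\]
The best previous result on these groups is Mather's, in the refined form
given by Chang, Kim and Koberda [CKK].

\begin{thm}\label{T:tame}
The group $\Diff^{k,\omega}_0(M)$ is simple in each of the following cases:

(i) $k\notin\{n,n+1\}$;

(ii) $k=n$ and $\lim_{t\to0}\sup_x t\,\omega(x)/\omega(tx)=0$;

(iii) $k=n+1$ and $\lim_{t\to0}\sup_x\omega(tx)/\omega(x)=0$.
\end{thm}

The conditions in (ii) and (iii) come from a rescaling that gains nothing at
smoothness $n+1$. They leave out a family of groups on each side of $C^{n+1}$:

\medskip
\textit{Case (a)}: $k=n$, and $\omega$ is close to the Lipschitz modulus, for
example $\omega(t)=t\log(e/t)$.

\textit{Case (b)}: $k=n+1$, and $\omega$ is weaker than all H\"older moduli,
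for example $\omega(t)=1/\log(1/t)$ near $0$.
\medskip

Simplicity can fail near this threshold. Mather [M3] found a non-trivial
homomorphism to $\R$ on the group of compactly supported diffeomorphisms of the
line with derivative of bounded variation. Whether $\Diff^{k,\omega}_0(\R)$,
$k=1,2$, is simple for every $\omega$ is recorded as open in [CKK, Section 1].
Our main result treats both cases in every dimension.

\begin{thm}\label{T:main}
Let $k\ge1$ and let $\omega$ be any modulus of continuity. If $k=1$, assume
that $\omega(t)=O(t^\alpha)$ for some $\alpha>0$. Then $\Diff^{k,\omega}_0(M)$
is simple.
\end{thm}

\begin{cor}\label{C:all}
(1) If $(n,k)\ne(1,1)$, then $\Diff^{k,\omega}_0(M)$ is simple for every
$\omega$.

(2) If $n=k=1$, it is simple whenever $\omega(t)/\sqrt t$ is monotone near $0$.
\end{cor}

Indeed, Theorem~\ref{T:tame} covers the case $k=1<n$ and the case of a
non-increasing $\omega(t)/\sqrt t$, and Theorem~\ref{T:main} covers the rest.
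The only groups that we do not decide are those with $n=k=1$ and an oscillating
modulus that neither satisfies (ii) nor is bounded by a positive power.

Taking the union over $\omega$ shows that $\Diff^{n+1}_0(M)$ is simple too.
The statement for a fixed $\omega$ asks for much more, since the commutators
must keep the modulus. A diffeomorphism of class $C^{k,\omega}$ may use all of
$\omega$ at every point and every scale, so it cannot be approximated in norm
by smooth ones, and infinitely many scales must be treated at once.

We cut a diffeomorphism into pieces and spread them out by an expanding family
of maps. Such families were built from matrices with algebraic entries by
Bourgain and Yehudayoff [BY] and by Boutonnet, Ioana and Salehi Golsefidy
[BIS]. Those results do not suffice here. The coarse pieces displace the fine
ones, so the maps that actually act on the fine pieces are perturbations of the
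chosen maps. Our second result produces expansion in spite of such
perturbations. We state it as a game on $\T^n=\R^n/\mathbb Z^n$.

Fix $\alpha\in(0,1]$ and $\gamma,c\in(0,1/4]$. Put $\delta_j=2^{-j}$ and
$j^-=\lceil\gamma j\rceil$. For a cube $R$, let $\ell(R)$ be its side, $x_R$
its centre, and $\Lambda R$ the closed concentric cube of side
$\Lambda\ell(R)$. By rescaling one smooth function, choose $0\le\psi_R\le1$
equal to $1$ on $R$ and supported in $2R$.

A \emph{position} is a tuple $\Psi=(\Psi_1,\dots,\Psi_m)$ of maps of $\T^n$;
we call the indices \emph{labels}. The game starts at
$\Psi^{j_0}=(\id,\dots,\id)$. In round $j\ge j_0$, the first player chooses
\[
\xi^j_a=\delta_j\sum_R t^j_{a,R}\,\psi_R,\qquad t^j_{a,R}\in[0,1]^n,
\]
where $R$ runs over the dyadic cubes of side $\delta_{j^-}$. The second player
replies with any position $\Psi^{j+1}$ such that
\[
\sup|\Psi_a^{j+1}-\Psi_a^j-\xi_a^j|\le\delta_j^{1+c},\qquad
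\|\Psi^{j+1}_a-\id\|_{C^{1,\alpha}}\le\tfrac14-\delta_{j+1}^{1/4}.
\]
For large $j_0$ the \emph{passive} reply $\Psi^{j+1}=\Psi^j+\xi^j$ is always
legal. The positions converge uniformly to a tuple $\Psi^\infty$ of
diffeomorphisms, and we put
\[
TV=\frac1m\sum_{a=1}^m V\circ\Psi^\infty_a .
\]

\begin{thm}\label{T:game}
There is $C=C(n,\alpha,\gamma,c)$ with the following property. For every $m$
and every sufficiently large $j_0$, there are a number $\nu_0$ and a strategy
of the first player which guarantees that
\[
\|TV\|_2\le Cm^{-1/4}\|V\|_2
\]
for all $V\in L^2(\T^n)$ whose Fourier coefficients vanish for $|\nu|<\nu_0$.
\end{thm}

The link between Theorems~\ref{T:main} and~\ref{T:game} has a parallel in the work of
Buhovski and Muraviev [BM] on growth gaps. They study an interval
diffeomorphism through its displacement $f-\id$, and exploit the gap between
the size $t\omega(t)$ of a displacement and the much larger scale $t$ on which
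it varies. We use a similar gap as a delay. A piece supported in a cube of side $t$
moves points by $O(t^k\omega(t))$, so a decision about it is felt only at much
finer scales. This is the origin of the exponent $1+c$ in the game. The
polynomial growth of derivatives along a parabolic orbit [PS, BM] enters in
Lemma~\ref{L:sum}.

Several other ideas are borrowed. Lemma~\ref{L:sum} is a form of the infinite
repetition trick of Anderson [A] and Mather. Lemma~\ref{L:CZ} combines the
discretization of concave functions in [BK] with the Calder\'on--Zygmund
decomposition of Sobolev functions [Au]. Lemma~\ref{L:route} is in the spirit
of on-line matching in expanders [FFP]. The proof of Theorem~\ref{T:game} is
modelled on random lifts of graphs [BL, ACKM]; in particular, the sparsity of
small subgraphs is the inductive invariant of [BL]. Shifts were used to build
monotone expanders of slowly growing degree in [DW].

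\section{Simplicity: proof of Theorem 3}

For every $k$ and $\omega$, the group $\Diff_0^{k,\omega}(M)$ is generated by
the corresponding groups of coordinate balls, and its commutator subgroup is
simple (see [E, M1, CKK]). So it is enough to prove that
$\mathcal G=\Diff^{k,\omega}_0(\R^n)$ is perfect. We write $\langle f\rangle$
for the class of $f$ in the abelianization of $\mathcal G$, with additive
notation.

Normalize $\omega(1)=1$, and recall that $\omega(t)/t$ is non-increasing. Fix
$\alpha\in(0,1]$ with $t^k\omega(t)=O(t^{1+\alpha})$, and put
\[
N=n+k+2,\qquad \gamma=\frac1{4N},\qquad c=\frac{\alpha\gamma}2 .
\]
We use the norms
\[
\|V\|_\omega=\sup|V|+\sup_{0<|x-y|\le1}\frac{|V(x)-V(y)|}{\omega(|x-y|)},
\qquad \|u\|=\|u\|_{C^k}+\|D^ku\|_\omega .
\]
The letter $C$ denotes constants depending only on $n,k,\omega$. The letter $K$
denotes constants that may also depend on auxiliary parameters, such as $m$ and
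$j_0$, but never on $\e$ or $j$. Let $B_\rho$ be the ball of radius $\rho$
about the origin, and let $\varphi_t$ be a standard mollifier supported in
$B_t$. Functions and diffeomorphisms supported in $B_{1/5}$ are also regarded
as living on $\T^n$. For such functions $\|u\|\le C\|D^ku\|_\omega$.

If $\|F-\id\|$ is small, the chain rule gives
\begin{equation}\label{E:chain}
\begin{gathered}
\|v\circ F\|\le C\|v\|,\qquad \|F^{-1}-\id\|\le C\|F-\id\|,\\
\|D^k(v\circ F)-(D^kv)\circ F\|_\omega\le C\|F-\id\|\,\|v\|.
\end{gathered}
\end{equation}
We also use two identities. The first is
\begin{equation}\label{E:prod}
h_r\cdots h_1-\id=\sum_{a=1}^r(h_a-\id)\circ h_{a-1}\cdots h_1 .
\end{equation}
It shows that $\|h_r\cdots h_1-\id\|\le C\sum\|h_a-\id\|$ when this sum is
small. The second, for $h=\id+v$, is
\begin{equation}\label{E:conj}
ghg^{-1}-\id=(Av)\circ g^{-1},\qquad A(x)=\int_0^1Dg(x+tv(x))\,dt .
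\end{equation}

Let $\mathcal S$ be the group of sequences $\mathbf h=(h_r)_{r\ge0}$ in
$\mathcal G$, supported in a common ball, for which $\|h_r-\id\|$ decays
exponentially. By \eqref{E:prod}, the product
$\pi(\mathbf h)=\lim h_r\cdots h_0$ exists in $\mathcal G$. Put
$\Sigma(\mathbf h)=\langle\pi(\mathbf h)\rangle$.

\begin{lem}\label{L:sum}
The map $\Sigma$ is a homomorphism. It is unchanged when each $h_r$ is
conjugated by $e_rg$, where $(e_r)\in\mathcal S$ and $g\in\mathcal G$ is of
class $C^{k+2}$.
\end{lem}

\begin{proof}
Let $\mathsf s$ be the time-one map of a compactly supported smooth vector
field equal to $-x_1x$ on $B_2$. Let $B$ be the ball of radius $1/8$ about
$(3/4,0,\dots,0)$. On $B$ we have $\mathsf s^r(x)=x/(1+rx_1)$ for $r\ge0$. The
sets $\mathsf s^r(B)$ are convex, and they are pairwise disjoint because
$\mathsf s$ adds $1$ to $1/x_1$. The derivatives of order at most $k+2$ of
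$\mathsf s^r$ on $B$, and of $\mathsf s^{-r}$ on $\mathsf s^r(B)$, grow at most
polynomially in $r$. By \eqref{E:conj}, if $\mathbf h\in\mathcal S$ is
supported in $B$, then $(\mathsf s^rh_r\mathsf s^{-r})\in\mathcal S$. Let
$\Pi(\mathbf h)$ be the product of this sequence. Its factors have disjoint
supports, so $\Pi$ is a homomorphism.

Put $t_r=\pi(h_r,h_{r+1},\dots)$, $\mathbf t=(t_r)$ and
$\mathbf t'=(t_{r+1})$. These sequences belong to $\mathcal S$, and
\[
\mathbf h=(\mathbf t')^{-1}\mathbf t,\qquad
\Pi(\mathbf t)=\mathsf s\,\Pi(\mathbf t')\,\mathsf s^{-1}\,t_0 .
\]
Hence $\langle\Pi(\mathbf h)\rangle=\langle t_0\rangle=\Sigma(\mathbf h)$, and
$\Sigma$ is a homomorphism on sequences supported in $B$. Conjugation by a
fixed $g$ of class $C^{k+2}$ preserves $\mathcal S$ and conjugates
$\pi(\mathbf h)$, so it does not change $\Sigma$. Any ball can be moved into
$B$ in this way. Both assertions follow.
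\end{proof}

We now describe the basic move. Let $w=(w_1,\dots,w_m)$ be small vector
functions and let $g=(g_1,\dots,g_m)$ be diffeomorphisms of $\T^n$. Put
$F_0=\widetilde F_0=\id$ and
\[
F_a=\id+w_1+\dots+w_a,\qquad h_a=F_aF_{a-1}^{-1}=\id+w_a\circ F_{a-1}^{-1},
\]
\[
\widetilde F_a=(g_a^{-1}h_ag_a)\cdots(g_1^{-1}h_1g_1),\qquad
\Psi_a[w,g]=F_{a-1}^{-1}\,g_a\,\widetilde F_{a-1}.
\]
The move replaces $F_m=h_m\cdots h_1$ by $\widetilde F_m$. Suppose that
$W=\sum\|w_a\|$ and $\beta=\max\|g_a-\id\|_{C^N}$ are small. Applying
\eqref{E:chain}--\eqref{E:conj} to each factor, we get
\begin{equation}\label{E:move}
\Big\|D^k(\widetilde F_m-\id)-\sum_a(D^kw_a)\circ\Psi_a[w,g]\Big\|_\omega
\le C(\beta+W)W,
\end{equation}
with $C$ independent of $m$. So the pieces are moved by the maps
$\Psi_a[w,g]$, which depend on the pieces themselves. The next lemma makes
these maps expanding.

A \emph{rule of size $\e$} starts from a tuple $w^{j_0}$ and, in round $j$,
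produces a tuple $w^{j+1}$ from the positions $\Psi^{j_0},\dots,\Psi^j$, in
such a way that
\[
\|w_a^j\|\le\e,\qquad \sup|w^{j+1}_a-w^j_a|\le\delta_j^{1+\alpha}.
\]
Along any play, $w^j$ converges in $C^k$ to a tuple $w$ with $\|w_a\|\le\e$.

\begin{lem}\label{L:real}
Given $m$ and a small $\beta>0$, there are $j_0$, $\nu_0$, $K$ and $C^N$
diffeomorphisms $g_a^*$ with the following property. For every rule of
sufficiently small size $\e$, there are a play and diffeomorphisms $g_a$ such
that:

(i) $\|g_a-\id\|_{C^N}\le\beta$ and $\|g_a-g_a^*\|_{C^N}\le K\e^{1/4}$;

(ii) $\Psi^\infty=\Psi[w,g]$, where $w$ is the limit of the rule along the play;

(iii) $\|TV\|_2\le Cm^{-1/4}\|V\|_2+C\|SV\|_2$ for all $V$, where $S$ is the
projection onto the frequencies $|\nu|<\nu_0$.
\end{lem}

\begin{proof}
We have $\|\xi_a^j\|_{C^N}\le C\delta_j^{1/2}$. Take $j_0$ so large that
Theorem~\ref{T:game} applies and the sum of these bounds is at most $\beta/2$.
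The first player follows the strategy of that theorem, which gives (iii). Let
$g^*$ be the limit position when all replies are passive.

Let $j_1$ be the largest integer with $\delta_{j_1}^2\ge\e$. In the rounds
$j<j_1$ we reply passively, and we put $g^j=\Psi^j$ for $j\le j_1$. Then
$\sup|\Psi^{j_1}-\Psi[w^{j_1},g^{j_1}]|\le K\e\le K\delta_{j_1}^2$. In each
round $j\ge j_1$ we shall construct $g^{j+1}$ such that
\begin{equation}\label{E:correct}
\begin{gathered}
\|g^{j+1}-g^j\|_{C^N}\le K\delta_j^{1/2},\\
\sup\big|\Psi[w^{j+1},g^{j+1}]-\Psi[w^j,g^j]-\xi^j\big|\le K\delta_j^{1+2c},
\end{gathered}
\end{equation}
and we reply $\Psi^{j+1}=\Psi[w^{j+1},g^{j+1}]$. For small $\e$, all the
$g^j_a$ then stay $\beta$-close to $\id$ in $C^N$, the replies are legal, and
$g=\lim g^j$ satisfies (i) and (ii).

Write $\delta=\delta_j$. Omit the index $j$, and use primes for the index
$j+1$. Call a function $\zeta$ \emph{slow} if $|\zeta|\le K\delta$ and
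\[
|\zeta(x)-\zeta(y)|\le K\delta^{1+2c}\quad\text{whenever }|x-y|\le\delta^{2\gamma}.
\]
The functions $\xi_a$ are slow, since $|D\xi_a|\le C\delta^{1-\gamma}$. So is
every function of size $O(\delta^{1+\alpha})$, in particular $w_a'-w_a$. A slow
function stays slow after composition on the right with a Lipschitz map, and
after multiplication by a $C^\alpha$ function. For maps $C^{1,\alpha}$-close to
$\id$ with $F'-F$ and $G'-G$ slow,
\[
F'G'-FG=(F'-F)\circ G'+(DF\circ G)(G'-G)+O(\delta^{1+\alpha}),
\]
\[
F'^{-1}-F^{-1}=D(F^{-1})\cdot\big((F-F')\circ F'^{-1}\big)+O(\delta^{1+\alpha}).
\]
Thus having a slow difference is preserved by composition and inversion.

We define $g_a'$ by induction on $a$. Suppose that $g_b'-g_b$ is slow for all
$b<a$. Then $F'_{a-1}-F_{a-1}$ and $\widetilde F'_{a-1}-\widetilde F_{a-1}$ are
slow. Since $g_a=F_{a-1}\Psi_a[w,g]\widetilde F_{a-1}^{-1}$, the function
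\[
\zeta=F'_{a-1}\circ(\Psi_a[w,g]+\xi_a)\circ(\widetilde F'_{a-1})^{-1}-g_a
\]
is slow. Put $g_a'=g_a+\varphi_{\delta^{2\gamma}}*\zeta$. The added term is
slow, it differs from $\zeta$ by at most $K\delta^{1+2c}$, and its $C^N$ norm
is at most $K\delta^{1-2\gamma N}=K\delta^{1/2}$. This gives
\eqref{E:correct}. The constant grows only during the $m$ steps of this
induction, so it does not depend on $j$.
\end{proof}

Next we split $\omega$ into blocks of scales. Put $s_0=1/100$, and let
$s_{i+1}$ be the largest $s>0$ for which both
\[
\omega(s)\le\tfrac12\omega(s_i)\qquad\text{and}\qquad
\omega(s)/s\ge2\omega(s_i)/s_i .
\]
One of the two is then an equality. Put $b_i=\omega(s_i)$ and
$b_i'=\omega(s_{i+1})/s_{i+1}$. If there is no such $s$, the sequence ends with
$s_{i+1}=0$, and we put $b'_i=\sup\omega(t)/t\le2\omega(s_i)/s_i$. We claim that
\begin{equation}\label{E:blocks}
\sum_i\min(b_i,tb_i')\le C\omega(t),\qquad 0<t\le1 .
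\end{equation}
For $t\ge s_0$ this follows from $\sum b_i\le2\omega(s_0)$. Let
$s_{i+1}\le t\le s_i$. By geometric decay, the terms after the $i$-th
contribute at most $2\omega(s_{i+1})$, and those before it at most
$2t\omega(s_i)/s_i$. The $i$-th term is bounded by one of these two numbers,
and each of them is at most $2\omega(t)$. This proves \eqref{E:blocks}. As a
consequence,
\begin{equation}\label{E:assemble}
|Z_i|\le Ab_i\ \text{ and }\ \mathrm{Lip}\,Z_i\le Ab_i'\ \text{ for all } i
\quad\Longrightarrow\quad \Big\|\sum_iZ_i\Big\|_\omega\le CA .
\end{equation}

\begin{lem}\label{L:CZ}
Given $\lambda,\theta\in(0,1)$, there is $\vartheta>0$ with the following
property. Let $u$ be supported in $B_{1/8}$, with $\|u\|\le\e$ and
\[
\|D^ku(\cdot+h)-D^ku\|_{L^2(\T^n)}\le\vartheta\e\,\omega(|h|),\qquad|h|\le1 .
\]
Then $u=u_*+\sum_i\sum_{Q\in\mathcal Q_i}u_{i,Q}$, where all terms are
supported in $B_{1/6}$ and $\|u_*\|\le C\lambda\e$. Each $\mathcal Q_i$ is a
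family of disjoint dyadic cubes of total volume at most $\theta$, whose doubles
have bounded overlap. The function $u_{i,Q}\in W^{k+1,\infty}$ is supported in
$2Q$ and, with $\ell=\ell(Q)$,
\begin{equation}\label{E:piece}
|D^ru_{i,Q}|\le C\e\,\ell^{k-r}\min(b_i,\ell b_i')\quad(r\le k),\qquad
|D^{k+1}u_{i,Q}|\le C\e b_i' .
\end{equation}
\end{lem}

\begin{proof}
Write $u=\varphi_{s_0}*u+\sum u_i$, where
$u_i=\varphi_{s_{i+1}}*u-\varphi_{s_i}*u$ and $\varphi_0*u=u$. A translation by
$1/2$ along an axis moves the support of $u$ off itself, so
$\|D^ku\|_2\le\vartheta\e$. Hence $\|\varphi_{s_0}*u\|\le C\vartheta\e$. Put
\[
G_i=|D^ku_i|/b_i+|D^{k+1}u_i|/b_i' .
\]
The usual estimates for mollifiers, in $L^\infty$ and in $L^2$, give
$G_i\le C\e$ and $\|G_i\|_2\le C\vartheta\e$. (If $s_{i+1}=0$, then $D^ku$ is
Lipschitz and we use difference quotients.)

Fix $i$. Let $\Omega$ be the open set where the uncentred maximal function of
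$G_i$ exceeds $\lambda\e$. For small $\vartheta$, uniformly in $i$, it has
volume at most $\theta$ and lies in $B_{1/6}$. Let $\mathcal Q_i$ be a Whitney
decomposition of $\Omega$ into dyadic cubes. Thus the cubes $2Q$ lie in
$\Omega$ and have bounded overlap, two of them that meet have comparable sides,
and a fixed dilate of $Q$ meets the complement of $\Omega$. In particular the
mean of $G_i$ over $2Q$ is at most $C\lambda\e$. Take a partition of unity
$\phi_Q$ on $\Omega$, with $\phi_Q$ supported in $\frac32Q$ and
$|D^r\phi_Q|\le C\ell^{-r}$.

Let $p_Q$ be the polynomial of degree at most $k$ for which all derivatives of
$u_i-p_Q$ of order at most $k$ have mean zero on $2Q$. Put
$u_{i,Q}=\phi_Q(u_i-p_Q)$. Poincar\'e's inequality in $L^\infty$ gives
\eqref{E:piece}. In $L^1$, it shows that the mean of $|u_i-p_Q|$ over $2Q$ is
at most $C\lambda\e\,\ell^k\min(b_i,\ell b_i')$. If $\frac32Q'$ meets $Q$, then
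$2Q\cap2Q'$ contains a cube of comparable size. By the equivalence of norms on
polynomials,
\[
|D^r(p_{Q'}-p_Q)|\le C\lambda\e\,\ell^{k-r}\min(b_i,\ell b_i')\quad\text{on }Q .
\]
The series $\sum_Qu_{i,Q}$ converges in $W^{k+1,1}$. Put
$v_i=u_i-\sum_Qu_{i,Q}$. On $Q$ we have
$v_i=p_Q+\sum_{Q'}\phi_{Q'}(p_{Q'}-p_Q)$, and $D^kp_Q$ is the mean of $D^ku_i$
over $2Q$. Therefore
\[
|D^kv_i|\le C\lambda\e b_i,\qquad |D^{k+1}v_i|\le C\lambda\e b_i'
\]
on $\Omega$. The same bounds hold almost everywhere off $\Omega$, where these
derivatives agree with those of $u_i$ and $G_i\le\lambda\e$. By
\eqref{E:assemble}, $u_*=\varphi_{s_0}*u+\sum v_i$ is as required.
\end{proof}

The last lemma assigns labels to the cubes of one block while the game is being
played.

\begin{lem}\label{L:route}
Given $q\ge1$, there is $\eta>0$ with the following property. Let $\mathcal Q$
be a family of disjoint dyadic cubes of total volume at most
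$\theta<\delta_{j_0}^n$. There is a procedure which in round $j$, using only
$\Psi^{j_0},\dots,\Psi^j$, selects some dyadic cubes $P$ of side $\delta_j$,
disjoint from those selected earlier, and gives each a set $S_P$ of $q$ labels.
If the limit position satisfies
\begin{equation}\label{E:mix}
\frac1m\sum_a|Y\cap(\Psi_a^\infty)^{-1}(X)|\le\eta\sqrt{|X|\,|Y|}
\end{equation}
for all measurable $X,Y$ with $|X|\le3\theta$, then every cube of $\mathcal Q$
lies in a selected cube, and no point belongs to more than $C$ of the sets
$(\Psi_a^\infty)^{-1}(2P)$, $a\in S_P$.
\end{lem}

\begin{proof}
For a dyadic cube $P$ of side $\delta_j$, let $\tau(P,a)$ be the dyadic cube of
side $\delta_j$ that contains $(\Psi^j_a)^{-1}(x_P)$. We call it a \emph{cell}.
All later positions are within $C\delta_j$ of $\Psi^j$. So for a large
$\Lambda=\Lambda(n)$ and every child $P'$ of $P$,
\begin{equation}\label{E:cells}
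(\Psi_a^\infty)^{-1}(2P)\subset\Lambda\tau(P,a),\qquad
\Lambda\tau(P',a)\subset\Lambda\tau(P,a).
\end{equation}

The procedure keeps a growing family of \emph{used} cells. In round $j$, a cube
$P$ of side $\delta_j$ is \emph{free} if it lies in no selected cube. It is
\emph{threatened} if, for more than $m/2$ labels $a$, the cube
$\Lambda\tau(P,a)$ meets $\Lambda\tau'$ for some used cell $\tau'$. A label $a$
is \emph{admissible} for $P$ if $\Lambda\tau(P,a)$ meets no $\Lambda\tau'$ with
$\tau'$ used in an earlier round.

As long as some free cube belongs to $\mathcal Q$ or is threatened, we select
it. We then assign $q$ admissible labels to each cube selected in this round,
so that the corresponding cells are all distinct and include all cells used so
far in this round. These cells become the used cells of the round. Labels
become final at the end of the round. If an assignment is impossible, we cancel
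the round and select nothing afterwards.

When a round ends, no free cube is threatened. By \eqref{E:cells}, each free
cube of the next round therefore has at least $m/2$ admissible labels. If no
round is cancelled, every cube of $\mathcal Q$ lies in a selected cube.
Moreover, the sets $\Lambda\tau(P,a)$, $a\in S_P$, are disjoint for different
rounds, and within one round they are dilates of distinct cells. By
\eqref{E:cells} this gives the bound on the overlap.

It remains to show that \eqref{E:mix} prevents cancellation. We use it in the
following form. Suppose that $X$ is a union of disjoint cubes $P$, that
$|X|\le3\theta$, and that each $P$ has $(\Psi_a^\infty)^{-1}(P)\subset Y$ for
at least $m/2$ labels. Then
\begin{equation}\label{E:expand}
|X|\le C\eta^2|Y| .
\end{equation}

Call a selected cube \emph{extra} if it is not in $\mathcal Q$. We prove by
induction on the selections that the assignment exists and that the extra cubes
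have total volume at most $\theta$. The first selected cube belongs to
$\mathcal Q$, so each selected cube has volume at most $\theta$. Thus the
selected cubes, including the new one, have total volume at most $3\theta$.

Take any family of cubes selected in the current round. Apply \eqref{E:expand}
with $Y$ the union of their sets $\Lambda\tau(P,a)$ over admissible labels. For
small $\eta$, it shows that there are at least $q$ times as many such cells as
cubes. By Hall's theorem, $q$ copies of each cube can be matched to distinct
cells. We can reach such a matching from the previous one by augmenting paths,
and then all previously matched cells remain matched. So the assignment exists.

Now let $X$ be the union of the extra cubes, and let $Y$ be the union of the
cubes $3\Lambda\tau'$ over all used cells. Then $|Y|\le Cq\theta$. Each extra
cube $P$ was threatened by cells of side at least $\ell(P)$, so
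$(\Psi_a^\infty)^{-1}(P)\subset Y$ for more than $m/2$ labels. By
\eqref{E:expand}, $|X|\le C\eta^2q\theta\le\theta$ for small $\eta$. This
completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $f$ be supported in $B_{1/10}$, with $\|f-\id\|\le\e$. For small $\e$ we
transform $f$, in two steps, into a diffeomorphism $f'$ with the same
properties for $\e/2$.

\begin{clm}\label{Cl:average}
Fix $\vartheta>0$. For small $\e$ we can write $f=f_0L$, with
$\|L-\id\|_{C^N}\le K\e$, and apply to $f_0$ one move provided by
Lemma~\ref{L:real}, so that the result $f_1=\id+u$ is supported in $B_{1/8}$
and satisfies
\[
\|u\|\le C\e,\qquad\|D^ku(\cdot+h)-D^ku\|_2\le\vartheta\e\,\omega(|h|)
\quad(|h|\le1).
\]
The parameters $m,\beta$ of the move depend only on $\vartheta$, and $C$ does
not depend on $\vartheta$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{Cl:average}]
Take a small $\beta$ and $m\ge\beta^{-4}$, and let $\nu_0$ be given by
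Lemma~\ref{L:real}. Put $L=\id+\varphi_\sigma*(f-\id)$ and
$f_0=fL^{-1}=\id+u_0$. Then $\|u_0\|\le C\e$ and $\sup|u_0|\le C\sigma\e$. Put
$V=D^ku_0$. We choose $\sigma$ so small that
\[
\|DSV\|_2\le C\nu_0^{k+1}\sigma\e\le\beta\e .
\]
Apply Lemma~\ref{L:real} to the constant rule $w_a=u_0/m$, and let
$f_1=\widetilde F_m$. By \eqref{E:move}, $\|D^ku-TV\|_\omega\le C\beta\e$ for
small $\e$. In particular $\|u\|\le C\e$.

Let $t=|h|$, $V_1=\varphi_t*V$ and $V_0=V-V_1$. Then $|V_0|\le C\e\omega(t)$
and $|DV_1|\le C\e\omega(t)/t$. Also $\|SV_0\|_2\le t\beta\e$ and
$\|SDV_1\|_2\le\beta\e$. We have $t\le\omega(t)$ and
$|D\Psi_a^\infty-I|\le C\beta$. So Lemma~\ref{L:real}(iii), applied to $V_0$
and to $DV_1$, gives
\[
\|TV(\cdot+h)-TV\|_2\le2\|TV_0\|_2+t\|D(TV_1)\|_2\le C\beta\e\,\omega(t).
\]
It remains to take $\beta$ small compared with $\vartheta$.
\end{proof}

\begin{clm}\label{Cl:spread}
There is $\vartheta>0$ for which the following holds. For small $\e$, the map
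$f_1$ of Claim~\ref{Cl:average} can be written as $f_1=eF_m$, with
$\|e-\id\|\le C\e$, so that one move provided by Lemma~\ref{L:real}, with fixed
parameters, gives $f_2=e\widetilde F_m$ with the following property. The map
$f'(x)=f_2(2x)/2$ is supported in $B_{1/10}$, and $\|f'-\id\|\le\e/2$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{Cl:spread}]
We choose the parameters in the following order. Take a small $\lambda$, to be
fixed at the end, and an integer $q\ge1/\lambda$. Let $\eta$ be given by
Lemma~\ref{L:route}. Take $m$ so large that $Cm^{-1/4}\le\eta/2$ in
Lemma~\ref{L:real}(iii), and put $\beta=\lambda/m$. That lemma gives $j_0$ and
$\nu_0$. The left side of \eqref{E:mix} equals $\int_YT1_X$, and
$\|S1_X\|_2\le C\nu_0^{n/2}|X|$. So we can choose $\theta<\delta_{j_0}^n$ such
that (iii) implies \eqref{E:mix}. Finally, let $\vartheta$ be given by
Lemma~\ref{L:CZ}, and decompose $u=f_1-\id$ by that lemma, with $C\e$ in place
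of $\e$.

Run the procedure of Lemma~\ref{L:route} separately for each family
$\mathcal Q_i$, all in the same play. For a cube $P$ selected for the $i$-th
family, put $u_{i,P}=\sum_{Q\subset P}u_{i,Q}$. This function is supported in
$2P$. Define
\[
w_a^j=\frac1q\sum_i\ \sum_{P:\ \ell(P)>\delta_j,\ a\in S_P}u_{i,P}.
\]
By \eqref{E:piece}, the bounded overlap and \eqref{E:assemble}, we have
$\|w_a^j\|\le C\e$. By \eqref{E:piece} and \eqref{E:blocks},
\[
\sup|w_a^{j+1}-w_a^j|\le C\e\,\delta_j^k\sum_i\min(b_i,\delta_jb_i')
\le C\e\,\delta_j^k\omega(\delta_j)\le\delta_j^{1+\alpha}.
\]
These bounds hold whether or not a round is cancelled. So we have a rule of
size $C\e$, and Lemma~\ref{L:real} provides a play and maps $g_a$. The limit
position satisfies \eqref{E:mix}, so the conclusions of Lemma~\ref{L:route}
hold for every $i$.

In particular $\sum_aw_a=u-u_*$. Hence $f_1=eF_m$, where
$e=\id+u_*\circ F_m^{-1}$ and $\|e-\id\|\le C\lambda\e$. Furthermore,
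\[
\sum_a(D^kw_a)\circ\Psi_a^\infty=\sum_iZ_i,\qquad
Z_i=\frac1q\sum_P\sum_{a\in S_P}(D^ku_{i,P})\circ\Psi^\infty_a .
\]
The series for $Z_i$ converges in $W^{1,1}$, and the supports of its terms have
bounded overlap. Thus $|Z_i|\le C\e b_i/q$ and $\mathrm{Lip}\,Z_i\le C\e b'_i/q$.
By \eqref{E:assemble}, and by \eqref{E:move} with $W\le Cm\e$,
\[
\|f_2-\id\|\le C\big(\lambda+1/q+m\beta+m^2\e\big)\e\le C\lambda\e
\]
for small $\e$. The map $f_2$ is supported in $B_{1/5}$, so $f'$ is supported
in $B_{1/10}$ and $\|f'-\id\|\le C\lambda\e$. This $C$ depends only on
$n,k,\omega$, and we take $\lambda\le1/(2C)$.
\end{proof}

We now iterate. Put $f^{(0)}=f$ and $f^{(r+1)}=(f^{(r)})'$, applying the claims
with $\e_r=2^{-r}\e$. The number of factors in each move does not depend on
$r$, and every factor is within $K\e_r$ of $\id$. So the factors with a given
index form a sequence in $\mathcal S$.

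Cut off the conjugating maps by replacing $g$ with $\id+\chi_0(g-\id)$, where
the fixed smooth function $\chi_0$ equals $1$ on $B_{1/4}$ and is supported in
$B_{1/2}$. This does not change the conjugates. By Lemma~\ref{L:real}(i), the
maps that conjugate the $a$-th factors then have the form $e_rg^*_a$, with
$(e_r)\in\mathcal S$. The final dilation is also conjugation by a fixed smooth
element of $\mathcal G$. Lemma~\ref{L:sum} now gives
\[
\Sigma\big((f^{(r)})_r\big)=\Sigma\big((f^{(r+1)})_r\big)+\Sigma\big((L^{(r)})_r\big).
\]
The product of the maps $L^{(r)}$ converges in $C^N$. Since $N\ge n+2$, it is a
product of commutators in $\Diff^N_0(\R^n)\subset\mathcal G$, by
Theorem~\ref{T:Mather}. So the last term vanishes. On the other hand, the
definition of $\Sigma$ gives
$\Sigma((f^{(r)})_r)=\Sigma((f^{(r+1)})_r)+\langle f\rangle$. Hence
$\langle f\rangle=0$.

Finally, let $f\in\mathcal G$ be arbitrary. After a conjugation, $f$ and its
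isotopy are supported in $B_{1/20}$. Join $\id$ to a close smooth approximation
of $f$ by a smooth isotopy, and join this approximation to $f$ by a straight
segment. We get a path $f_t$ of diffeomorphisms supported in $B_{1/10}$ that is
continuous in the norm $\|\cdot\|$. Since
$f_{t'}f_t^{-1}=\id+(f_{t'}-f_t)\circ f_t^{-1}$, the map $f$ is a finite
product of elements as close to $\id$ as we wish. Thus $\langle f\rangle=0$,
and $\mathcal G$ is perfect.
\end{proof}

\section{Expansion: proof of Theorem 4}

In this section $C$ depends only on $n,\alpha,\gamma,c$. We begin with a
counting lemma.

\begin{lem}\label{L:walks}
Let $\Gamma$ be a loopless multigraph with degrees at most $D$. Suppose that
each connected subgraph with at most $p$ edges has an orientation with
out-degrees at most $d$. Then the number of closed walks of length $2p$ from a
given vertex $o$ that use no edge exactly once is at most $(CdD)^p$.
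\end{lem}

\begin{proof}
The edges of such a walk form a connected subgraph $H\ni o$ with at most $p$
edges. Fix an orientation of $H$ as above, and let $i_u$ be the in-degree of
the vertex $u$. Give each edge pointing to $u$ the weight $(D/i_u)^{1/2}\ge1$.
The weighted adjacency matrix of $H$ is $B+B^*$, where by Cauchy--Schwarz
\[
|(Bx)_u|^2\le D\sum_{v\to u}|x_v|^2 .
\]
Hence $\|B\|^2\le dD$, and the closed walks of length $2p$ from $o$ in $H$ have
total weight at most $(4dD)^p$. A walk that uses every edge of $H$ at least
twice has weight at least $\prod_u(D/i_u)^{i_u}$. So it suffices to prove that
\begin{equation}\label{E:graphs}
\sum_H\prod_u(i_u/D)^{i_u}\le C^p .
\end{equation}

Explore $H$ from $o$, processing the vertices in the order of discovery. At
$u$, first list the edges pointing to $u$ that have not been listed. Then, for
each undiscovered vertex that is the head of an edge leaving $u$, list one such
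edge. The ends of listed edges count as discovered. Every edge is eventually
listed. Let $y_u$ be the number of edges of the second kind listed at $u$. Put
$z_u=1$ if $u$ was discovered through an edge of the second kind, and $z_u=0$
otherwise. Then $\sum y_u=\sum z_u\le p$ and $\sum i_u\le p$, so the sequence
of triples $(i_u,y_u,z_u)$ takes at most $C^p$ values. For each value, the
number of graphs $H$ is at most
\[
\prod_uD^{y_u}\binom D{i_u-z_u}\le\prod_u\frac{D^{i_u}}{(i_u-z_u)!}.
\]
Since $i^i/(i-z)!\le(2e)^i$ for $z\in\{0,1\}$, we obtain \eqref{E:graphs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:game}]
Choose a smooth function $\chi$ supported in $B_1$, with $\int\chi=0$ and
$\widehat\chi\ne0$ on $1\le|\nu|\le2$. Let $\Delta_J$ be convolution with
$2^{nJ}\chi(2^Jx)$. We shall find $J_1$ such that the first player can
guarantee
\begin{equation}\label{E:band}
\|T\Delta_J\|_{L^2\to L^2}\le Cm^{-1/2}\qquad\text{for all }J\ge J_1 .
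\end{equation}

This is enough. Let $\Pi_J$ be the projection onto the frequencies
$2^J\le|\nu|<2^{J+1}$, and let $\Pi_{-1}$ be the projection onto constants.
Then \eqref{E:band} gives $\|T\Pi_J\|\le Cm^{-1/2}$. Composition with a
bi-Lipschitz map and multiplication by a $C^\alpha$ function are bounded on the
Sobolev space $H^{\alpha/2}$. So both $T$ and $T^*$ have norm at most $C$ on
that space. Therefore, for $J\ge J_1$ and all $J'$,
\[
\|\Pi_{J'}T\Pi_J\|\le C\min\big(m^{-1/2},2^{-\alpha|J-J'|/2}\big).
\]
Schur's test now gives the theorem, with $\nu_0=2^{J_1}$.

Fix $\kappa=\kappa(n)\ge2$ such that in every play
\begin{equation}\label{E:kappa}
\sum_{i\ge j}\sup|\xi_a^i|\le\frac{\kappa\delta_j}4,\qquad
\sup|\Psi_a^{j'}-\Psi_a^j|\le\frac{\kappa\delta_j}4\quad(j\le j'\le\infty).
\end{equation}
If $\Psi$ and $\Theta$ are maps of the torus whose derivatives are within $1/2$
of $I$, then linear interpolation between them gives
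\begin{equation}\label{E:stable}
\|(\Delta_JV)\circ\Psi-(\Delta_JV)\circ\Theta\|_2\le C2^J\sup|\Psi-\Theta|\,\|V\|_2 .
\end{equation}
By \eqref{E:kappa} and \eqref{E:stable}, a play that violates \eqref{E:band}
has a finite initial part all of whose continuations violate it. Such a game is
determined [GS]: if the second player has no winning strategy, the first player
wins by always moving so that this remains true. It is therefore enough to
defeat each fixed strategy of the second player, with $J_1$ and $C$ independent
of that strategy.

We do this by playing at random. Let the variables $t^j_{a,R}$ be independent
and uniform in $[0,1]^n$, and let $\bar\xi^j$ be the corresponding functions.
The first player uses these variables rounded down to $\delta_j\mathbb Z^n$.
Then $\Psi^j$ is a finitely valued measurable function of the variables of the
rounds before $j$. Put
\[
\Theta^j=\Psi^j+\sum_{i\ge j}\bar\xi^i .
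\]
For large $j_0$ we have $|D\Theta_a^j-I|\le1/2$. The rules of the game give
\begin{equation}\label{E:theta}
\sup|\Psi_a^\infty-\Theta_a^j|\le C\delta_j^{1+c}.
\end{equation}
Note that $\Theta^j$ involves no reply made in round $j$ or later.

Define a bipartite multigraph $\Gamma_j$ on two copies, left and right, of the
set of dyadic cubes of side $\delta_j$. An edge with label $a$ joins the left
cube $R$ to the right cube $R'$ if
$\mathrm{dist}(\Psi_a^j(R),R')\le\kappa\delta_j$. Each vertex has at most $C$
edges with a given label. By \eqref{E:kappa}, for $j'>j$ the passage to dyadic
ancestors maps the edges of $\Gamma_{j'}$ to edges of $\Gamma_j$ with the same
labels.

Colour the edges of each $\Gamma_j$ with $C$ colours so that, if two edges have
the same colour and the same label, then no cube of side $\delta_j$ touches
both of their left ends. Thus, in one colour class of $\Gamma_{j^-}$, the
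restrictions $\bar\xi_a^j|_R$ belonging to different edges $(a,R,R')$ depend on
disjoint sets of variables.

Let $d$ be a large constant. A \emph{core} is a non-empty set of vertices, each
of which is joined to this set by edges with at least $d$ different labels. Let
$\mu_j$ be the least size of a core in $\Gamma_j$, or $\infty$ if there is
none. The ancestors of a core form a core, so $\mu_j$ is non-decreasing.

\begin{clm}\label{Cl:core}
One can choose $d$, independently of $m$, so that for all large $j_0$ there is
$c_*=c_*(j_0,\gamma)>0$ with the following property. With probability at least
$3/4$, we have $\mu_j\ge c_*j^2$ for all $j\ge j_0$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{Cl:core}]
Put $A=\lceil16/\gamma^2\rceil$ and $j_*=\lceil j_0/\gamma\rceil$. Let
$j\ge j_*$, $j'=\lfloor(1+c)j\rfloor$ and $p=\min(\mu_{j^-},j^2)$. Condition on
the rounds before $j$, which determine $p$. We show that $\mu_{j'}\le Ap$ has
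probability at most $2^{-j}$.

Suppose that $\Gamma_{j'}$ has a core with at most $Ap$ vertices. Their
ancestors in $\Gamma_{j^-}$ form a core, so there are at least $p$ ancestors.
Each of them meets the images of at least $d$ edges of the core with different
labels. Hence the edges of the core have at least $dp/2$ different images. So
we can choose $l=\lceil dp/C\rceil$ edges $(a,Q,Q')$ of the core whose images
$(a,R,R')$ are distinct and have the same colour. By \eqref{E:kappa} and
\eqref{E:theta}, each of them satisfies
\begin{equation}\label{E:hit}
|\Theta_a^j(x_Q)-x_{Q'}|\le C\delta_{j'} .
\end{equation}

Fix any $l$ triples $(a,Q,Q')$ with such images. Condition on all the variables
except the $l$ corresponding variables $t^j_{a,R}$. Since $\psi_R(x_Q)=1$, the
events \eqref{E:hit} are independent, and each has probability at most
$C\delta_{j'}/\delta_j\le C2^{-cj/2}$. There are at most $2^{3njAp}$ choices
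for the vertices of the core. Given these, there are at most $m(Ap)^2$ choices
for each triple. Since $p\le j^2$, for large $j_0$ the total probability is at
most
\[
2^{3njAp}\big(Cm(Ap)^22^{-cj/2}\big)^l\le2^{3njAp-cjl/4}\le2^{-j},
\]
provided that $d$ is large in terms of $n,\gamma,c$.

So with probability at least $3/4$ we have
$\mu_{2j}\ge A\min(\mu_{j^-},j^2)$ for all $j\ge j_*$. Put $c_*=(2j_*+2)^{-2}$.
Then $\mu_J\ge1\ge c_*J^2$ for $j_0\le J\le2j_*+1$. For larger $J$, take
$j=\lfloor J/2\rfloor\ge J/4$. We have $j_0\le j^-<J$, so by induction
$\mu_J\ge Ac_*(\gamma J/4)^2\ge c_*J^2$.
\end{proof}

\begin{clm}\label{Cl:trace}
Let $J$ be large in terms of $m$ and $j_0$, and put
$j=\lfloor J/(1+c/2)\rfloor$. The probability that $\mu_{j^-}\ge c_*(j^-)^2$
and the inequality \eqref{E:band} fails for this $J$ is at most $C2^{-J}$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{Cl:trace}]
Condition on all the variables except those of round $j$. This fixes
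$\Gamma_{j^-}$, and we may assume that $\mu_{j^-}\ge c_*(j^-)^2>J+1$. By
\eqref{E:stable} and \eqref{E:theta}, replacing $\Psi^\infty$ by $\Theta^j$
changes $T\Delta_J$ by at most $C2^{-cj/2}$ in norm.

For each edge $e=(a,R,R')$ of $\Gamma_{j^-}$, define an operator by
\[
X_eV=1_R\cdot\big(\Delta_J(1_{R'}V)\big)\circ\Theta_a^j .
\]
By \eqref{E:kappa} and the support of $\chi$, we have
$\sum_eX_eV=\sum_a(\Delta_JV)\circ\Theta_a^j$. Each $X_e$ has operator norm at
most $C$ and Hilbert--Schmidt norm at most $C2^{nJ/2}$.

On $R$, the variable $t^j_{a,R}$ translates $\Theta_a^j$ by
$\delta_jt^j_{a,R}$. Averaging over it convolves the kernel of $\Delta_J$ with
the normalized indicator of a cube of side $\delta_j$. Since $\int\chi=0$, the
result has $L^1$ norm at most $C2^{-J}/\delta_j\le C2^{-cj/2}$. Hence
$\|\mathbb EX_e\|\le C2^{-cj/2}$. The degrees in $\Gamma_{j^-}$ are at most
$Cm$, so
\[
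\Big\|\sum_e\mathbb EX_e\Big\|\le Cm2^{-cj/2}.
\]

Put $Y_e=X_e-\mathbb EX_e$, and let $Y$ be the sum of the $Y_e$ over one colour
class. Its terms are independent and have mean zero. Expand
\[
\mathbb E\,\mathrm{tr}(YY^*)^J=
\sum\mathbb E\,\mathrm{tr}\big(Y_{e_1}Y_{e_2}^*\cdots Y_{e_{2J-1}}Y_{e_{2J}}^*\big).
\]
A term vanishes unless $e_1,\dots,e_{2J}$ is a closed walk that uses no edge
exactly once. Every term is at most $C^J2^{nJ}$ in absolute value.

A connected subgraph with at most $J$ edges has at most $J+1<\mu_{j^-}$
vertices, so it contains no core. Hence each of its subgraphs has a vertex of
degree at most $Cd$. Orienting the edges away from such a vertex, deleting it
and repeating, we get an orientation with out-degrees at most $Cd$. So
Lemma~\ref{L:walks} applies. There are at most $2^{nJ}$ starting vertices, and
$d$ is a constant. Therefore
\[
\mathbb E\|Y\|^{2J}\le\mathbb E\,\mathrm{tr}(YY^*)^J\le(Cm)^J .
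\]
By Markov's inequality, $\|Y\|\le C\sqrt m$ except with probability $2^{-J}$.
Summing over the colours, we get
$\|T\Delta_J\|\le Cm^{-1/2}+C2^{-cj/2}$ except with probability $C2^{-J}$. For
large $J$ the second term is at most $m^{-1/2}$.
\end{proof}

Choose $J_1$ so large that Claim~\ref{Cl:trace} applies to all $J\ge J_1$ and
the sum of its probabilities is at most $1/4$. With Claim~\ref{Cl:core}, this
shows that \eqref{E:band} holds with probability at least $1/2$. None of the
constants depends on the strategy of the second player. So that player has no
winning strategy, and Theorem~\ref{T:game} is proved.
\end{proof}

\end{document}
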